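\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\oS}{\overline{S}}
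\newcommand{\oO}{\overline{O}}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\ad}{ad}

\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\title[Homology of the Torelli commutator subgroup]{The commutator subgroup of the Torelli group inherits homological finiteness up to degree $2g-5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	For $k \leqslant 2g-5$, we prove that the $k$th homology of the commutator subgroup of the genus-$g$ Torelli group is a torsion module over the abelianized Torelli group. It is finitely generated as an abelian group whenever it is finitely generated as a module, for instance if the Torelli group is of type $\FP_k$. The same criterion holds for all terms of the lower central series and of the Johnson filtration. The proof uses curve complexes to reduce the problem to surface braid groups.
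\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction and preliminaries}

Let $\Sigma_g$ be a closed connected oriented surface of genus $g \geqslant 3$, and let $\Sigma_g^1$ be the complement of an open disk in it. We write $\Mod(S)$ for the \emph{mapping class group} of a compact oriented surface $S$ relative to its boundary, and put $\cM_g \coloneqq \Mod(\Sigma_g)$. The action on $H \coloneqq H_1(\Sigma_g;\Z) = H_1(\Sigma_g^1;\Z)$ defines the \emph{Torelli group} $\cI_g$ through the exact sequence
\[
	1 \longrightarrow \cI_g \longrightarrow \cM_g \longrightarrow \Sp_{2g}(\Z) \longrightarrow 1,
\]
and likewise $\cI_g^1 \leqslant \Mod(\Sigma_g^1)$. By theorems of Johnson \cite{J1,J3}, the group $\cI_g$ is finitely generated, and $[\cI_g,\cI_g]$ has finite index in the \emph{Johnson kernel} $\cK_g$.

The quotient $\cI_g/\cK_g$ is infinite, so there is no formal reason for finiteness properties of $\cI_g$ to pass to these subgroups. In degree one they nevertheless do. For $g \geqslant 4$, Dimca and Papadima \cite{DP} showed that $\dim H_1(\cK_g;\Q) < \infty$, and Church, Ershov, and Putman \cite{CEP}, following Ershov and He \cite{EH}, showed that $[\cI_g,\cI_g]$ is finitely generated. In genus three, finite generation of $H_1$ is due to Gaifullin \cite{G2} for $\cK_3$ and to Pshenichnyi \cite{P} for $[\cI_3,\cI_3]$.

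At the other end, $\cK_g$ has cohomological dimension $2g-3$ \cite{BBM}, and $H_{2g-3}(\cK_g;\Z)$ contains a free $\Z[\cI_g/\cK_g]$-module of infinite rank \cite{G1}. We show that the behavior seen in degree one persists in all degrees below the top two.

\begin{maintheorem} \label{theorem:A}
	Let $\cN \leqslant \cK_g$ be a normal subgroup of $\cM_g$ such that $\cI_g/\cN$ is nilpotent, and let $k \leqslant 2g-5$. Then $H_k(\cN;\Z)$ is finitely generated as an abelian group if and only if it is finitely generated as a $\Z[\cI_g/\cN]$-module. In particular, it is a finitely generated abelian group if $\cI_g$ is of type $\FP_k$.
\end{maintheorem}

The theorem applies to $[\cI_g,\cI_g]$, to $\cK_g$, and to all later terms of the lower central series and of the Johnson filtration. It rests on a statement that needs no finiteness assumption. For an abelian quotient, that statement takes the following form.

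\begin{maintheorem} \label{theorem:B}
	Let $\cN$ be $[\cI_g,\cI_g]$ or $\cK_g$, and let $k \leqslant 2g-5$. Every element of $H_k(\cN;\Z)$ is annihilated by a product $p_1(a_1) \cdots p_r(a_r)$, where the polynomials $p_i \in \Z[t]$ are monic and the elements $a_i \in \cI_g/\cN$ have infinite order. Consequently, for every field $\F$,
	\[
		H_k\bigl(\cI_g; \operatorname{Frac}\F[\cI_g/\cK_g]\bigr) = 0.
	\]
\end{maintheorem}

Gaifullin \cite{G3} recently proved that $H_k(\cI_g;\Z)$ is finitely generated for $k \leqslant g-2$. His method verifies the hypothesis of Theorem~\ref{theorem:A} in that range.

\begin{maincorollary} \label{corollary:C}
	If $\cN$ is as in Theorem~\ref{theorem:A} and $k \leqslant g-2$, then $H_k(\cN;\Z)$ is finitely generated.
\end{maincorollary}

For $g=3$ and $k=1$ this includes the closed-surface results of \cite{G2,P}, which we do not use. For $g-1 \leqslant k \leqslant 2g-5$ we do not prove finite generation outright. Doing so would imply finite generation of $H_k(\cI_g;\Z)$ in these degrees, whereas the only positive case known beyond \cite{G3} is $H_2(\cI_3;\Z)$ \cite{G4}. We also leave aside the degree $2g-4$.

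\subsection{Johnson homomorphisms}

The \emph{Johnson homomorphism} $\tau\colon \cI_g^1 \to \Lambda^3H \subset \Hom(H,\Lambda^2H)$ records the classes of $f(\gamma)\gamma^{-1}$ in $\Lambda^2H$ for $\gamma \in \pi_1(\Sigma_g^1)$; see \cite{J0}. It induces an equivariant surjection
\[
	\overline{\tau}\colon \cI_g \longrightarrow U \coloneqq \Lambda^3H/(\Omega \wedge H)
\]
with kernel $\cK_g$, where $\Omega \in \Lambda^2H$ is the symplectic element. The group $U$ is free abelian, and $U \otimes \Q$ is an irreducible representation of $\Sp_{2g}$. The contraction $\kappa\colon \Lambda^3H \to H$ given by the intersection form is injective on $\Omega \wedge H$. We need three further facts.

\begin{itemize}
	\item[(J1)] If disjoint nonseparating curves $y$, $z$ cut $\Sigma_g$ into two pieces, neither of which is an annulus, then the bounding pair map $T_yT_z^{-1}$ has nonzero image in $U$ \cite{J0}.
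	\item[(J2)] If curves $y$, $z$ meet twice and fill a four-holed sphere in $\Sigma_g^1$, then $[T_y,T_z] \in \cI_g^1$ and $\tau([T_y,T_z]) = \pm v_1 \wedge v_2 \wedge v_3$, where the $v_i$ are the classes of any three boundary curves of that sphere \cite{Ch}.
	\item[(J3)] The $\cM_g$-module $\cI_g^{\mathrm{ab}}$ has a finite filtration whose factors are subquotients of tensor powers of $H$. Indeed, it is an extension of $U$ by a space of Boolean polynomials, and the latter is filtered by degree \cite{J3}.
\end{itemize}

\subsection{Complexes of curves and arcs}

For a compact connected surface $S$, put $w(S) \coloneqq -\chi(S)$. A simple closed curve is \emph{essential} if it neither bounds a disk nor is parallel to the boundary. The simplices of the curve complex $\cC(S)$ are the sets of isotopy classes of essential curves that have disjoint representatives.

\begin{itemize}
	\item[(C1)] Let $\partial S \ne \varnothing$ and $w(S) > 0$. Then $\cC(S)$ is $(w(S)-2)$-connected if $S$ has positive genus, and $(w(S)-3)$-connected if $S$ is planar \cite{H2}.
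	\item[(C2)] Let $w(S') > 0$, and let $S$ be $S'$ with an open disk removed. The curves of $S$ that stay essential in $S'$ span a subcomplex of $\cC(S)$, and the fibers of its projection to $\cC(S')$ are trees \cite[\S 7]{KLS}. Hence this projection is a homotopy equivalence over every subcomplex of $\cC(S')$.
	\item[(C3)] Let $S$ have genus $h \geqslant 1$ and one boundary component, containing two distinct points $p$, $q$. The complex of systems of arcs from $p$ to $q$ with disjoint interiors and connected complement is $(2h-2)$-connected \cite{H1}; see also \cite[\S 4]{W}.
\end{itemize}

\subsection{Small modules}

Let $G$ be a polycyclic group, so that $\Z[G]$ is Noetherian. A $G$-module is \emph{built from} modules $V_\alpha$ if each of its finitely generated submodules has a finite filtration in which every factor is a subquotient of some $V_\alpha$. Such modules are closed under subquotients, sums, and extensions. The first nonzero term of a filtration gives the following principle:
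\begin{equation} \label{eq:Principle}
	\parbox{0.8\textwidth}{\emph{a nonzero module built from the $V_\alpha$ has a nonzero submodule that is a subquotient of a single $V_\alpha$.}}
\end{equation}
Given a normal subgroup $G_0 \leqslant G$, we call a $G$-module \emph{locally finite over $G_0$} if its finitely generated $G$-submodules are finitely generated over $G_0$. This property is also preserved by subquotients, sums, and extensions.

From now on, fix $\cN$ as in Theorem~\ref{theorem:A} and put
\[
	\Gamma \coloneqq \cM_g/\cN,\qquad Q \coloneqq \cI_g/\cN,\qquad Q_0 \coloneqq \cK_g/\cN.
\]
For a subgroup $L \leqslant U = Q/Q_0$, let $Q_L$ be its preimage in $Q$. For a $Q$-module $V$, let $V[L]$ be the sum of all $Q_L$-submodules of $V$ that are finitely generated over $Q_0$. Since $Q_L$ is normal, $V[L]$ is a $Q$-submodule. It depends only on $L \otimes \Q$, and the equality $Q_{L+L'} = Q_LQ_{L'}$ gives
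\begin{equation} \label{eq:Intersection}
	V[L] \cap V[L'] = V[L+L'].
\end{equation}

\begin{definition}
	A $Q$-module is \emph{small} if it is built from modules $V$ each of which satisfies $V = V[L]$ for some nonzero $L \leqslant U$.
\end{definition}

\subsection{Notation and structure of the paper}

Homology has integer coefficients unless others are shown, and $\gamma_iG$ denotes the lower central series of $G$, with $\gamma_1G = G$. For a group $G$ with a homomorphism to $Q$ and a nonnegative chain complex $K$ of $G$-modules, put
\[
	\cH_j(G) \coloneqq H_j(G;\Z[Q]),\qquad \cH_j(G;K) \coloneqq H_j(G; K \otimes \Z[Q]).
\]
These are $Q$-modules, and $\cH_j(\cI_g) = H_j(\cN)$. The argument is divided into three steps.

\textbf{Step \hyperref[section:Step1]{1}.} A $\Gamma$-module that is small and finitely generated over $Q$ is finitely generated over $\Z$.

\textbf{Step \hyperref[section:Step2]{2}.} If $P$ is the group that braids $n$ boundary components of a subsurface of positive genus, then the Torelli part of $P$ has small homology in degrees at most $n-3$.

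\textbf{Step \hyperref[section:Step3]{3}.} By induction over subsurfaces, $H_k(\cN)$ is small for $k \leqslant 2g-5$.

\noindent
Theorem~\ref{theorem:A} combines Steps 1 and 3, and Theorem~\ref{theorem:B} is a special case of Step 3. Section~\ref{section:Stable} contains the proof of Corollary~\ref{corollary:C}.

\section{Finite generation of small modules} \label{section:Step1}

The proposition below plays the role that \cite[Theorem~D]{G2} plays in \cite{P}. The use of the irreducibility of $U \otimes \Q$ goes back to Dimca and Papadima \cite{DP}.

\begin{proposition} \label{proposition:Criterion}
	Let $F$ be a $\Gamma$-module that is small and finitely generated as a $Q$-module. Then $F$ is a finitely generated abelian group.
\end{proposition}

We begin with two lemmas on nilpotent groups, of which the second is needed in Section~\ref{section:Step2}. Both are in the spirit of the analogues of Bernstein's inequality studied by Brookes and Groves \cite{BG}.

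\begin{lemma} \label{lemma:Commutator}
	Let $N$ be a finitely generated nilpotent group. An $N$-module $F$ that is finitely generated over $[N,N]$ is finitely generated over $\Z$.
\end{lemma}

\begin{proof}
	Fix a finite symmetric generating set of $N$ and a finitely generated subgroup $F_0 \leqslant F$ that generates $F$ over $[N,N]$. There is a finite set $D \subset [N,N]$ such that $xF_0 \subset \sum_{d \in D} dF_0$ for every generator $x$. Suppose that $y \in N$ has word length $n$. Applying this inclusion $n$ times shows that $yF_0$ lies in a sum of subgroups $zF_0$, where
	\[
		z = (y_1d_1y_1^{-1}) \cdots (y_nd_ny_n^{-1}),\qquad d_l \in D,\quad |y_l| \leqslant n.
	\]
	We claim that $|z| = O(n^{1-1/c})$, where $c$ is the nilpotency class.

	The quotient of $N$ by its finite torsion subgroup is a lattice in a simply connected nilpotent Lie group. Write the Lie algebra as $\mathfrak{n}_1 \oplus \cdots \oplus \mathfrak{n}_c$ so as to split its lower central series. By Guivarc'h's estimate \cite{Gu}, the word length of $y$ agrees with $\max_i \|(\log y)_i\|^{1/i}$ up to additive and multiplicative constants. Since $(\log d_l)_1 = 0$, the $i$th component of $\exp(\ad \log y_l)\log d_l$ is $O(n^{i-2})$.

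	Multiply the norm on $\mathfrak{n}_i$ by $n^{-i}$. In the new norm the bracket is bounded uniformly in $n$, and the logarithm of each of the $n$ factors of $z$ has size $O(n^{-2})$. By the Baker--Campbell--Hausdorff formula, $\log z$ has size $O(n^{-1})$. In the old norm this says that $(\log z)_i = O(n^{i-1})$, which proves the claim.

	Thus, for all large $n$, the translates of $F_0$ by elements of length $n$ lie in the sum of its translates by shorter elements. Hence finitely many translates of $F_0$ span $F$.
\end{proof}

Say that an $N$-module is \emph{dominated} by a subgroup $R \leqslant N$ if it is a subquotient of an $N$-module generated by $R$-fixed vectors.

\begin{lemma} \label{lemma:TwoSubgroups}
	Let $N$ be a finitely generated nilpotent group, and let $F$ be a nonzero $N$-module dominated by both $R$ and $R'$. Then there are conjugates $R_1$ of $R$ and $R_1'$ of $R'$ such that $F$ contains a nonzero $\langle R_1,R_1' \rangle$-submodule that is finitely generated over $\Z$.
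\end{lemma}

\begin{proof}
	We use induction on the Hirsch length of $N$. Put $N' \coloneqq [N,N]$ and $N_1 \coloneqq RR'N'$.

	Suppose first that the normal subgroup $N_1$ has infinite index. An $N$-module generated by $R$-fixed vectors is a sum of $N_1$-modules, each generated by vectors fixed by one conjugate of $R$. The same holds for $R'$. Using \eqref{eq:Principle} twice, we find a nonzero $N_1$-submodule of $F$ that is dominated by a conjugate of $R$ and by a conjugate of $R'$. The induction hypothesis applies to it.

	Suppose now that $N_1$ has finite index. The subgroup $RN'$ is normal, so an $N$-module generated by $R$-fixed vectors is locally finite over $N'$ as an $RN'$-module. The same is then true of $F$, and similarly for $R'N'$. Since $N_1 = (RN')(R'N')$ has finite index, every cyclic $N$-submodule of $F$ is finitely generated over $N'$. By Lemma~\ref{lemma:Commutator}, it is finitely generated over $\Z$.
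\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:Criterion}]
	The quotient $V \coloneqq F/F[U]$ is a $\Gamma$-module with $V[U] = 0$. Suppose that $V \ne 0$, and choose a direct summand $L \leqslant U$ of maximal rank with $V[L] \ne 0$. Then $L \ne U$, and $L \ne 0$ by smallness and \eqref{eq:Principle}.

	Let $L_1,\ldots,L_m$ be distinct $\Sp_{2g}(\Z)$-translates of $L$. The submodules $V[L_i]$ are nonzero, because $\Gamma$ acts on $V$. Their sum is direct. Indeed, if $V[L_1]$ met the sum of the others nontrivially, then by \eqref{eq:Principle} a nonzero submodule of $V[L_1]$ would be a subquotient of some $V[L_i]$ with $i \ne 1$. By \eqref{eq:Intersection} it would lie in $V[L_1+L_i]$, contradicting the choice of $L$.

	Since $V$ is a Noetherian $Q$-module, $L$ has only finitely many translates. Its stabilizer therefore has finite index in $\Sp_{2g}(\Z)$ and is Zariski dense in $\Sp_{2g}$. This contradicts the irreducibility of $U \otimes \Q$. Hence $F = F[U]$, so $F$ is finitely generated over $Q_0$. The subgroup $[Q,Q]$ has finite index in $Q_0$, and Lemma~\ref{lemma:Commutator} finishes the proof.
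\end{proof}

\section{Smallness for surface braid groups} \label{section:Step2}

Put $\delta \coloneqq \partial\Sigma_g^1$. A compact connected subsurface $S \subset \Sigma_g^1$ is \emph{admissible} if it has positive genus, contains a collar of $\delta$, and has no disk among its complementary components. Let $h$ be its genus, and let $\delta, c_1,\ldots,c_n$ be its boundary curves, oriented as the boundary of $S$. Thus $w(S) = 2h+n-1$.

Extension by the identity gives a homomorphism $\Mod(S) \to \cM_g$. Let $\cI(S)$ be the preimage of $\cI_g$, and let $\rho\colon \Mod(S) \to \Gamma$ be the induced map. We apply $\tau$ and $\overline{\tau}$ to elements of $\cI(S)$ through this extension.

Attaching disks along $c_1,\ldots,c_n$ gives a surface $\oS$ of genus $h$ with boundary $\delta$. We refer to the attached disks as the \emph{holes}. Put
\[
	P \coloneqq \Ker\bigl(\Mod(S) \longrightarrow \Mod(\oS)\bigr).
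\]
By the Birman exact sequence \cite[\S 4.2]{FM}, $P = \pi_1(Y)$, where $Y$ is the aspherical manifold of ordered $n$-tuples of distinct points of $\Int\oS$, each equipped with a tangent direction. The goal of this section is the following statement.

\begin{proposition} \label{proposition:Braid}
	The module $\cH_j(P \cap \cI(S))$ is small for $j \leqslant n-3$.
\end{proposition}

Two auxiliary lemmas come first. Let $C \subset H_S \subset H$ be the span of the classes $[c_i]$ and the image of $H_1(S)$, respectively. Then $C$ is orthogonal to $H_S$, and $P$ acts trivially on $C$, on $H_S/C$, and on $H/H_S$. In the two lemmas, wedge products of these subgroups are understood as subspaces of the exterior algebra of $H \otimes \Q$.

\begin{lemma} \label{lemma:ThirdTerm}
	We have $\gamma_3P \subset \cI(S)$, and
	\[
		\tau(\gamma_3P) \subset C \wedge C \wedge H_S,\qquad \tau(\gamma_4P) \subset \Lambda^3C.
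	\]
	The group $N \coloneqq \rho(P)$ is finitely generated and nilpotent.
\end{lemma}

\begin{proof}
	Let $\Pi \coloneqq \pi_1(S)$, based on $\delta$, and put $\Pi_2 \coloneqq \Ker(\Pi \to H_1(\oS))$ and $\Pi_3 \coloneqq [\Pi,\Pi_2]$. The group $P$ acts trivially on $\Pi/\Pi_2$. It also acts trivially on $\Pi_2/\Pi_3$, which is generated by commutators and boundary loops. Hence its image $P'$ in $\Aut(\Pi/\Pi_3)$ is abelian, and $(\Pi/\Pi_3) \rtimes P'$ is nilpotent of class at most two.

	Let $\alpha$ be a path in $S$ from the base point to a point of $\partial S$. Then $f \mapsto (\alpha f(\alpha)^{-1}, f)$ is a homomorphism from $P$ to this semidirect product. So every $f \in \gamma_3P$ changes every such path by an element of $\Pi_3$. It follows that $f$ acts trivially on the quotient of $\pi_1(\Sigma_g^1)$ by the normal closure of $\Pi_3$. Therefore $f \in \cI(S)$, and $\tau(f)$ maps $H$ into $C \wedge H_S$.

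	Expand $\tau(f) \in \Lambda^3H$ in a rational basis adapted to $C \subset H_S \subset H$. In each monomial that occurs, the product of any two factors lies in $C \wedge H_S$. This gives the first inclusion. The second follows from it, since $\tau([p,f]) = (p-1)\tau(f)$ for $p \in P$.

	Finally, $P$ acts nilpotently on $H$. By (J3) it acts nilpotently on $\cI_g^{\mathrm{ab}}$, and hence on each $\gamma_iQ/\gamma_{i+1}Q$. Since $\gamma_3N \subset Q$, the group $N$ is nilpotent. It is finitely generated because $P$ is.
\end{proof}

Let $e$ be a nonseparating curve in $\oS$. Let $A$ and $B$ be disjoint nonempty subsets of $\{1,\ldots,n\}$ whose union is a proper subset. Take disjoint curves $e_1$, $e_2$, $e_3$ in $S$ that are isotopic to $e$ in $\oS$, with the following property: $e_1$, $e_2$ and $e_2$, $e_3$ bound adjacent annuli in $\oS$ that contain exactly the holes indexed by $A$ and by $B$, respectively. We call
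\[
	\bigl\langle T_{e_1}T_{e_2}^{-1},\ T_{e_2}T_{e_3}^{-1} \bigr\rangle \leqslant P
\]
a \emph{rotation subgroup of type} $(e,A,B)$. Conjugation in $P$ preserves the type.

\begin{lemma} \label{lemma:Rotations}
	Let $e$, $e'$ be nonisotopic nonseparating curves in a once-holed torus in $\oS$. Let $R$, $R'$ be rotation subgroups of types $(e,A,B)$ and $(e',A,B)$. Then $\langle R,R' \rangle$ contains an element $f \in \cI(S)$ with $\overline{\tau}(f) \ne 0$.
\end{lemma}

\begin{proof}
	Put $c_A \coloneqq \sum_{i \in A}[c_i]$ and $c_B \coloneqq \sum_{i \in B}[c_i]$.

	\emph{Case 1: $c_A$ and $c_B$ are linearly dependent.} In any linear relation among the $[c_i]$, the coefficients are constant along the boundary of each component of $\Sigma_g^1 \setminus \Int S$. So one of the sets $A$, $B$, $A \cup B$ indexes the whole boundary of a union of such components. The two curves $e_i$, $e_j$ that enclose this set then separate $\Sigma_g$. Each side contains at least one curve $c_l$, and no complementary component of $S$ in $\Sigma_g^1$ is a disk. Hence both sides have negative Euler characteristic. By (J1), we can take $f = T_{e_i}T_{e_j}^{-1} \in R$.

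	\emph{Case 2: $c_A \wedge c_B \ne 0$.} By Lemma~\ref{lemma:ThirdTerm}, the expression
	\[
		\mu(f_1,f_2,f_3) \coloneqq \tau\bigl([[f_1,f_2],f_3]\bigr) \bmod \Lambda^3C
	\]
	is a homomorphism in each variable $f_i \in P$. We claim that it depends only on the images of the $f_i$ in $H_1(\oS)^n$. The kernel of $P \to \pi_1(\oS)^n$ is normally generated by the central twists $T_{c_i}$ and by the loops that move one hole around another. If two holes are pushed along loops that cross once, the commutator of the pushes is conjugate to such a loop or to its inverse, up to central twists. Since $h \geqslant 1$, the kernel of $P \to H_1(\oS)^n$ is therefore generated by $[P,P]$ and central elements, and the claim follows.

	For $v \in H_1(\oS)$, let $v_A \in H_1(\oS)^n$ have entry $v$ at the places in $A$ and zero elsewhere, and define $v_B$ in the same way. The group $R$ contains an element $a$ with image $[e]_A$, and $R'$ contains an element $b$ with image $[e']_B$. Choose a curve $d$ in the given torus that meets $e$ once. Then $[e'] = m[d] + m'[e]$ with $m \ne 0$.

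	To evaluate $\mu$, enclose the holes of $A$ and of $B$ in disjoint disks $D_A$ and $D_B$, and push these disks as wholes. Pushes along disjoint parallel loops commute, so $\mu([e]_A,[e]_B,\,\cdot\,) = 0$. Next, take curves $\varepsilon_0$, $\varepsilon$, $\varepsilon_1$ parallel to $e$, with only $D_A$ between the first two and only $D_B$ between the last two. Then $T_\varepsilon T_{\varepsilon_0}^{-1}$ has image $\pm[e]_A$. In the four-holed sphere bounded by $\varepsilon_0$, $\varepsilon_1$, $\partial D_A$, $\partial D_B$, choose a curve $\beta$ that surrounds both disks and meets $\varepsilon$ twice.

	As above, the commutator of a push of $D_A$ along $e$ and a push of $D_B$ along $d$ is conjugate in $P$ to $(T_\beta z)^{\pm1}$, where $z$ is a product of twists about $\partial D_A$ and $\partial D_B$. The elements $z$ and $T_{\varepsilon_0}$ commute with each other and with $T_\beta$ and $T_\varepsilon$. So (J2) gives
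	\[
		\mu(a,b,a) = \pm m\,\tau([T_\beta,T_\varepsilon]) = \pm m\, c_A \wedge c_B \wedge [\varepsilon_0] \pmod{\Lambda^3C}.
	\]
	This is nonzero, because $[\varepsilon_0]$ is not orthogonal to $H_S$ and so does not lie in $C \otimes \Q$. Thus $f \coloneqq [[a,b],a]$ has $\tau(f) \ne 0$. Moreover, $\tau(f) \in C \wedge C \wedge H_S \subset \Ker\kappa$, and therefore $\overline{\tau}(f) \ne 0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:Braid}]
	Let $\widetilde{Y} \to Y$ be the regular covering with deck group $N = \rho(P)$. Put $F \coloneqq H_j(\widetilde{Y})$ and $N_0 \coloneqq N \cap Q$, so that
	\begin{equation} \label{eq:Induced}
		\cH_j(P \cap \cI(S)) = \Z[Q] \otimes_{\Z[N_0]} F.
	\end{equation}
	We first show that, for every nonseparating curve $e$ in $\oS$,
	\begin{equation} \label{eq:Built}
		\parbox{0.8\textwidth}{\emph{$F$ is built from $N$-modules each of which is dominated by the image of a rotation subgroup of some type $(e,A,B)$.}}
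	\end{equation}

	Choose an open annulus $Z = S^1 \times (0,1) \subset \Int\oS$ with core $e$ whose complement in $\Int\oS$ is a graph. To obtain one, collapse $\delta$ to a point, cut along $e$, and take a spine through that point. The \emph{height} of a point of $Z$ is its second coordinate. For $A$, $B$ as above, let $Y_{A,B} \subset Y$ consist of the configurations for which there are $0 < t_1 < t_2 < t_3 < 1$ with the following property: no point has height $t_i$, and the points with heights in $(t_1,t_2)$ and $(t_2,t_3)$ are exactly those indexed by $A$ and $B$, respectively. This is an open set. Let $Y'$ be the union of all the $Y_{A,B}$.

	A configuration whose points in $Z$ have at least three distinct heights lies in $Y'$. In any other configuration, all but at most two of the points lie on the graph or repeat the height of an earlier point. So $Y \setminus Y'$ is contained in finitely many submanifolds of codimension at least $n-2$. Since $j \leqslant n-3$, general position shows that the $j$th homology of the preimage of $Y'$ in $\widetilde{Y}$ surjects onto $F$.

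	The torus $S^1 \times S^1$ acts on $Y_{A,B}$ by rotating the points of $A$ and the points of $B$ around $Z$ independently, together with their tangent directions. Its two circle factors trace out generators of a rotation subgroup of type $(e,A,B)$. The action does not change heights, so it preserves every intersection of $Y_{A,B}$ with other sets of the cover. It lifts to an action of $\mathbb{R}^2$ on each component of the preimage of such an intersection. On that component, $\Z^2$ acts by the deck transformations coming from a rotation subgroup, and these are therefore homotopic to the identity. So the homology of the component is fixed by this subgroup. The Mayer--Vietoris spectral sequence of the finite cover now gives \eqref{eq:Built}.

	Let $\overline{F}$ be a nonzero quotient of the $N$-module $F$. A once-holed torus in $\oS$ contains infinitely many isotopy classes of nonseparating curves, while there are only finitely many pairs $(A,B)$. Apply \eqref{eq:Built} and \eqref{eq:Principle} to these curves one after another, each time passing to a nonzero submodule. After finitely many steps some pair $(A,B)$ has occurred twice. We then have a nonzero submodule of $\overline{F}$ dominated by the images of two subgroups as in Lemma~\ref{lemma:Rotations}. By Lemmas~\ref{lemma:TwoSubgroups} and~\ref{lemma:Rotations}, there are a nonzero $v \in \overline{F}$ and an element $q \in N_0 \setminus Q_0$ such that the vectors $q^iv$, $i \in \Z$, span a finitely generated abelian group. Consequently, the module
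	\[
		V \coloneqq \Z[Q] \otimes_{\Z[N_0]} \Z[N_0]v
	\]
	is generated by an element of $V[L]$, where $L \ne 0$ is generated by the image of $q$ in $U$. Hence $V$ is small.

	Finally, let $F'$ be the sum of all $N_0$-submodules of $F$ that become small after induction to $Q$. It is an $N$-submodule, since conjugation by $N$ preserves $Q$ and $Q_0$. If $F/F'$ were nonzero, the previous paragraph would allow us to enlarge $F'$. So $F' = F$, and \eqref{eq:Induced} is small.
\end{proof}

\section{\texorpdfstring{Smallness of $H_k(\cN)$}{Smallness of the homology}} \label{section:Step3}

We now pass from braid groups to the full Torelli groups of subsurfaces, keeping the notation of Section~\ref{section:Step2}.

\begin{proposition} \label{proposition:Induction}
	For every admissible $S$, the module $\cH_j(\cI(S))$ is small for $j \leqslant w(S)-4$.
\end{proposition}

The proof needs one algebraic lemma and two topological ones.

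\begin{lemma} \label{lemma:Extensions}
	Let $G$ be a group with a homomorphism to $Q$, let $G_1$ be a normal subgroup, and let $d \in \Z$.
	\begin{enumerate}
		\item Suppose that $\cH_j(G_1)$ is small for $j \leqslant d$. Let $K$ be a complex of $G/G_1$-modules with $H_i(K) = 0$ for $i < m$. Then $\cH_j(G;K)$ is small for $j \leqslant d+m$.
		\item Suppose that $G_1$ maps trivially to $Q$ and that $G$ acts trivially on $H_*(G_1)$. If $\cH_j(G)$ is small for $j \leqslant d$, then so is $\cH_j(G/G_1)$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	By the universal coefficient theorem, smallness of homology up to a given degree persists when the coefficients are tensored with an abelian group carrying the trivial action. Also, if a group acts on a small module by $Q$-automorphisms, then its homology with these coefficients is small, since it is a subquotient of a direct sum of copies of the module.

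	In (1), the hyperhomology and Hochschild--Serre spectral sequences show that $\cH_j(G;K)$ is built from the modules $H_p\bigl(G/G_1; \cH_q(G_1;H_i(K))\bigr)$ with $p+q+i = j$. The nonzero ones have $q \leqslant d$, so they are small.

	In (2), the cokernel of $\cH_j(G) \to \cH_j(G/G_1)$ is built from the modules $\cH_p(G/G_1;H_q(G_1))$ with $p < j$. Induction on $j$ gives the result.
\end{proof}

For a multicurve in $S$, its \emph{base} is the component containing $\delta$ of the complement of an open regular neighborhood. Let $X(S) \subset \cC(S)$ be the subcomplex of multicurves whose components are essential in $\oS$ and whose base has positive genus. Let $X(\oS) \subset \cC(\oS)$ be the subcomplex of multicurves whose base has positive genus. Filling the holes one at a time and using (C2), we obtain a $\Mod(S)$-equivariant map
\begin{equation} \label{eq:Forget}
	X(S) \longrightarrow X(\oS)
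\end{equation}
that is a homotopy equivalence. We do not determine the connectivity of $X(\oS)$; the following substitute is enough.

\begin{lemma} \label{lemma:Arcs}
	If $h \geqslant 2$, there is a $\Mod(\oS)$-complex $\cE$ with $\widetilde{H}_i(\cE) = 0$ for $i \leqslant 2h-4$ and an equivariant map $\cE \to X(\oS)$.
\end{lemma}

\begin{proof}
	Choose points $p$, $r$, $q$, $s$ on $\delta$, in this cyclic order. Call arcs of $\oS$ from $p$ to $q$ \emph{red}, and arcs from $r$ to $s$ \emph{blue}. Let $\mathcal{R}$ be the complex of red arcs from (C3). For a simplex $\sigma$ of $\mathcal{R}$, let $\mathcal{B}_\sigma$ be the complex of all systems of blue arcs that have disjoint interiors and miss $\sigma$. It is nonempty, since $\sigma$ has connected complement.

	The complex $\mathcal{B}_\sigma$ is contractible by Hatcher's surgery flow \cite{Ha}. Fix a vertex $\beta$. Given a blue system in minimal position with $\beta$, take the crossing closest to $r$ along $\beta$, and let $\alpha$ be the arc through it. Follow $\beta$ from $r$ to this crossing, and then follow $\alpha$ to $s$. The resulting blue arc can be made disjoint from $\sigma$ and from the whole system, and it crosses $\beta$ fewer times than $\alpha$ does. Repeating this replacement deforms $\mathcal{B}_\sigma$ into the star of $\beta$.

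	Form the cell complex with a cell $\sigma \times \sigma'$ for each simplex $\sigma$ of $\mathcal{R}$ and each simplex $\sigma'$ of $\mathcal{B}_\sigma$. Its projection to $\mathcal{R}$ is a homology isomorphism, because the fibers are contractible. Let $\cE$ be its $(2h-3)$-skeleton. By (C3), $\cE$ has the required homology.

	A cell $z$ of $\cE$ involves at most $2h-1$ arcs. The complement of a regular neighborhood of $\delta$ and these arcs has Euler characteristic at most $(1-2h)+(2h-1) = 0$, so it has a component that is not a disk. Let $T(z)$ be the union of the neighborhood with all complementary disks. It has positive genus, since a red and a blue arc have alternating endpoints on $\delta$. Hence $\partial T(z) \setminus \delta$ is a nonempty family of essential curves.

	For a chain of cells $z_0 < \cdots < z_l$, the surfaces $T(z_i)$ are nested. Their boundary curves other than $\delta$ therefore form a multicurve whose base contains $T(z_0)$. This defines an equivariant order-preserving map from the poset of such chains to the poset of simplices of $X(\oS)$. Its geometric realization is the required map.
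\end{proof}

Let $T$ be the base of a simplex of $X(S)$, and let $O$ be a component of the closure of $S \setminus T$. Let $\oO$ be $O$ with its holes filled. Let $\mathcal{L}(O) \subset \cC(O)$ be the full subcomplex spanned by the curves that do not bound a disk in $\oO$. Consider the multicurves consisting of all the curves of $O \cap T$ together with a possibly empty simplex of $\mathcal{L}(O)$. They form a basis of the augmented chain complex of $\mathcal{L}(O)$. Write $K(O)$ for this complex, graded by the total number of isotopy classes of curves.

\begin{lemma} \label{lemma:Outer}
	We have $H_i(K(O)) = 0$ for $i \leqslant w(O)$.
\end{lemma}

\begin{proof}
	Let $m$ be the number of circles in $O \cap T$. They are essential in $\oS$, so $\oO$ is not a disk. If $O$ is an annulus, then $K(O)$ has one generator, of degree $1 = w(O)+1$. If $O$ is an annulus with one hole, then $K(O)$ has one generator, of degree $2 = w(O)+1$. If $O$ has no holes and is not an annulus, then $\mathcal{L}(O) = \cC(O)$. By (C1), the homology of $K(O)$ then vanishes below degree $w(O)+m$ in positive genus, and below degree $w(O)+m-1$ in genus zero, where $m \geqslant 3$.

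	Every remaining $O$ arises from a surface $O'$ of the same kind, with $w(O') > 0$, by adding one hole. We follow Harer's argument from \cite{H2}. The vertices of $\mathcal{L}(O)$ that stay essential in $O'$ span a subcomplex that is homotopy equivalent to $\mathcal{L}(O')$ by (C2). Each other vertex bounds a pair of pants together with the new hole and a circle of $O \cap T$. Such vertices exist, no two of them are adjacent, and the link of each projects isomorphically onto $\mathcal{L}(O')$. Hence $\mathcal{L}(O)$ is homotopy equivalent to the join of $\mathcal{L}(O')$ with a nonempty discrete set. Adding the hole thus raises both $w$ and the vanishing range by one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:Induction}]
	Put $G \coloneqq \cI(S)$. We use induction on $3h+n$. If $h = 1$, then $w(S)-4 = n-3$. The assertion follows from Proposition~\ref{proposition:Braid} and Lemma~\ref{lemma:Extensions}(1), applied to the normal subgroup $P \cap G$ and to $K = \Z$. From now on let $h \geqslant 2$.

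	The group $P \cap G$ acts trivially on the complex $\cE$ of Lemma~\ref{lemma:Arcs}. The mapping cone of the augmentation $C_*(\cE) \to \Z$ has no homology below degree $2h-2$. By Proposition~\ref{proposition:Braid} and Lemma~\ref{lemma:Extensions}(1), the cokernel of
	\[
		\cH_j(G;C_*(\cE)) \longrightarrow \cH_j(G)
	\]
	is small for $j \leqslant (n-3)+(2h-2) = w(S)-4$. By Lemma~\ref{lemma:Arcs} and \eqref{eq:Forget}, this map factors through $\cH_j(G;C_*(X(S)))$. It remains to show that the latter module is small in the same range.

	The base $T$ of a simplex of $X(S)$ is admissible, and its value of $3h+n$ is smaller than that of $S$. Deleting a curve of $\partial T$ from the simplex increases this value, while deleting any other curve leaves the base unchanged. So this value defines a finite $G$-invariant filtration of $C_*(X(S))$. The associated graded complex is a direct sum, over the isotopy classes of bases $T$, of complexes $K_T$. Here $K_T$ is the tensor product of the complexes $K(O)$ over the components $O$ outside $T$, with degrees lowered by one. There is at least one such component, and the numbers $w(O)$ add up to $w(S)-w(T)$. Lemma~\ref{lemma:Outer} and the K\"unneth formula therefore give
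	\begin{equation} \label{eq:Graded}
		H_i(K_T) = 0 \quad\text{for } i < w(S)-w(T).
	\end{equation}

	Let $G_T \leqslant G$ be the stabilizer of $T$, and let $G_1$ be the image of $\cI(T)$ in $G$. Then $G_1$ is normal in $G_T$ and acts trivially on $K_T$. The kernel of $\cI(T) \to G_1$ consists of products of boundary twists \cite[Theorem~3.18]{FM}, so it is central. By the induction hypothesis and Lemma~\ref{lemma:Extensions}(2), $\cH_j(G_1)$ is small for $j \leqslant w(T)-4$. By \eqref{eq:Graded} and Lemma~\ref{lemma:Extensions}(1), $\cH_j(G_T;K_T)$ is small for $j \leqslant w(S)-4$. Shapiro's lemma shows that $\cH_j(G;C_*(X(S)))$ is built from these modules, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theorem:A} and~\ref{theorem:B}]
	Take $S = \Sigma_g^1$, so that $w(S)-4 = 2g-5$. Let $\cI_{g,1}$ be the Torelli group of $\Sigma_g$ with a marked point. Lemma~\ref{lemma:Extensions}(2) applies to both of the extensions
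	\[
		1 \to \langle T_\delta \rangle \to \cI_g^1 \to \cI_{g,1} \to 1,\qquad
		1 \to \pi_1(\Sigma_g) \to \cI_{g,1} \to \cI_g \to 1.
	\]
	Hence $H_k(\cN) = \cH_k(\cI_g)$ is small for $k \leqslant 2g-5$.

	Conjugation makes $H_k(\cN)$ a $\Gamma$-module, so Proposition~\ref{proposition:Criterion} gives the equivalence in Theorem~\ref{theorem:A}. If $\cI_g$ is of type $\FP_k$, then $\cH_k(\cI_g)$ is a subquotient of a finitely generated free module over the Noetherian ring $\Z[Q]$, and so it is finitely generated over $Q$.

	In Theorem~\ref{theorem:B}, the group $Q$ is abelian and $Q_0$ is finite. Let $V$ be a finitely generated module with $V = V[L]$ and $L \ne 0$, and let $a \in Q_L \setminus Q_0$. Each generator of $V$ is annihilated by a monic polynomial in $a$, and hence so is $V$. Multiplying such polynomials over the factors of a filtration of a cyclic submodule gives the required product. The same argument applies to $H_k(\cK_g;\F)$, which is small by the universal coefficient theorem. These products are nonzero in $\F[U]$, so $H_k(\cK_g;\F)$ vanishes after passing to the field of fractions.
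\end{proof}

\section{\texorpdfstring{The case $k \leqslant g-2$}{The case of degree at most g-2}} \label{section:Stable}

The next lemma adapts Gaifullin's argument from \cite{G3} to the coefficients $\Z[Q]$. It uses two results. For a primitive class $x \in H$, let $\cC_x \subset \cC(\Sigma_g)$ be the full subcomplex spanned by the curves representing $x$. Minahan \cite{M} proved that $\widetilde{H}_i(\cC_x) = 0$ for $i \leqslant g-3$. Tavgen's theorem \cite{T} implies that $\Sp_{2g}(\Z) = \langle t_{x_1} \rangle \cdots \langle t_{x_m} \rangle$ for some primitive classes $x_1,\ldots,x_m$, where $t_x$ is the symplectic transvection along $x$; see \cite[\S 5]{G3}.

\begin{lemma} \label{lemma:Bounded}
	For $k \leqslant g-2$, every finitely generated $\Gamma$-submodule of $H_k(\cN)$ is finitely generated over $Q$.
\end{lemma}

\begin{proof}
	Let $\Gamma_x \leqslant \Gamma$ be the preimage of $\langle t_x \rangle$. This polycyclic group acts on the spectral sequence for the action of $\cN$ on $\cC_x$. The first page is a direct sum of homology groups of stabilizers $\cN_\sigma$ of simplices. The twist about a curve of $\sigma$ fixes $\sigma$ and centralizes $\cN_\sigma$, since the Torelli group does not permute the curves of a simplex that it preserves. So this twist fixes the corresponding summand. Its image generates $\Gamma_x/Q$, and hence the first page is locally finite over $Q$.

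	By Minahan's theorem, the abutment in degree $k \leqslant g-2$ surjects onto $H_k(\cN)$. Thus $H_k(\cN)$ is locally finite over $Q$ as a $\Gamma_x$-module, for every primitive $x$. Since $\Gamma = \Gamma_{x_1} \cdots \Gamma_{x_m}$, applying this $m$ times proves the lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:C}]
	We argue by induction on $k$, assuming that $H_j(\cN)$ is a finitely generated abelian group for $j < k$. The groups $\cM_g$, $\Sp_{2g}(\Z)$, and $Q$ are of type $\FP_\infty$, and hence so is $\Gamma$; see \cite{H2} and \cite[Chapter~VIII]{B}. It follows that the $\Gamma$-modules $H_j(\cN)$ with $j < k$ are of type $\FP_\infty$.

	Take a resolution of $\Z$ by finitely generated free $\cM_g$-modules. Its $\cN$-coinvariants form a complex $F_*$ of finitely generated free $\Gamma$-modules with homology $H_*(\cN)$. Let $Z_j$ and $B_j$ be its cycles and boundaries. Starting from $Z_0 = F_0$, the exact sequences
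	\[
		0 \to B_j \to Z_j \to H_j(\cN) \to 0,\qquad 0 \to Z_{j+1} \to F_{j+1} \to B_j \to 0
	\]
	show successively that $Z_0,\ldots,Z_k$ are of type $\FP_\infty$. In particular, $H_k(\cN)$ is finitely generated over $\Gamma$. By Lemma~\ref{lemma:Bounded}, it is finitely generated over $Q$. Since $k \leqslant g-2 \leqslant 2g-5$, Theorem~\ref{theorem:A} shows that it is a finitely generated abelian group.
\end{proof}

\end{document}
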